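# Induced subgraphs without perfect matchings and hamiltonicity of highly connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Which families of forbidden induced subgraphs force a Hamilton cycle? We answer this question for highly connected graphs and arbitrary families. If a sufficiently highly connected graph $G$ is not hamiltonian, then it has a $k$-connected induced subgraph $F$ and a nonempty set $S\subseteq V(F)$ such that $F-S$ has at least $k|S|$ odd components. All vertices of these components have degree less than $|V(G)|/2$ in $G$. Hence, in every hereditary class, high connectivity forces Hamilton cycles if and only if it forces perfect matchings in graphs of even order. The method also shows that every connected vertex-transitive graph with a clique of order $25000$ is hamiltonian.

**Keywords:** induced subgraph; hereditary class; perfect matching; toughness; hamiltonian graph

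## 1 Introduction

Graphs are finite and simple unless they are called multigraphs. Undefined terms follow Bondy and Murty [4]. For $X\subseteq V(G)$, the set $N(X)$ consists of all vertices with a neighbor in $X$, so it may meet $X$. A graph is *$\mathcal H$-free* if it has no induced subgraph in the family $\mathcal H$. The graphs $K_{1,r}$ are the *stars*, and $K_{1,3}$ is the *claw*. An *end-vertex* is a vertex of degree one.

A graph is *Hamilton-connected* if every two vertices are joined by a Hamilton path. It is *$t$-tough* if $|S|\ge tc$ whenever deleting a set $S$ leaves $c\ge2$ components. Chvátal [9] conjectured that sufficiently tough graphs are hamiltonian.

The study of forbidden subgraphs for hamiltonicity has concentrated on small families and low connectivity. In the next theorem, $N$ is a triangle with a pendant edge at each vertex, and $W$ is a triangle with pendant paths of lengths one and two at distinct vertices.

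**Theorem 1** (Bedrossian [2]). *Let $R,S\ne P_3$ be connected graphs on at least three vertices. All 2-connected $\{R,S\}$-free graphs are hamiltonian if and only if one of $R,S$ is the claw and the other is an induced subgraph of $P_6$, $N$ or $W$.*

Brousek [5] described the induced subgraphs that are unavoidable in 2-connected non-hamiltonian claw-free graphs. Čada, Li, Ning and Zhang [6] used this description to allow induced copies of a graph $H$ whose end-vertices have large degree. They found all connected $H$ for which degree at least $n/3+1$ at these end-vertices makes a 2-connected claw-free graph on $n$ vertices hamiltonian. For $H=N$, the sharp bound $(n-2)/3$ conjectured by Broersma was later proved by Chiba and Fujisawa [7].

At higher connectivity one expects to forbid less. Matthews and Sumner [20] conjectured that 4-connected claw-free graphs are hamiltonian.

**Theorem 2** (Kaiser and Vrána [15]). *Every 5-connected claw-free graph of minimum degree at least 6 is hamiltonian.*

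Sumner [25] proved that $r$-connected $K_{1,r+1}$-free graphs of even order have perfect matchings. Jackson and Wormald [12] asked whether $(r+1)$-connected $K_{1,r+1}$-free graphs are hamiltonian for $r\ge3$. Kaiser and Vrána [16] noted that no connectivity was known to suffice, and showed that 52 suffices for line graphs of hypergraphs of rank 3. These questions are cases of the following one.

**Problem 1.** For which families $\mathcal H$ is every sufficiently highly connected $\mathcal H$-free graph hamiltonian?

There is an evident obstacle. For $k\ge2$, call $(F,S)$ a *$k$-barrier* if $F$ is $k$-connected, $\emptyset\ne S\subseteq V(F)$, and $F-S$ has at least $k|S|$ components, all of odd order. Our main result says that this is the only obstacle. It also locates vertices of small degree, in the spirit of [6].

**Theorem 3.** *For every $k\ge2$ there is an integer $f(k)$ with the following property. If an $f(k)$-connected graph $G$ on $n$ vertices is not hamiltonian, then there is a $k$-barrier $(F,S)$ such that $F$ is an induced subgraph of $G$ and every vertex of $F-S$ has degree less than $n/2$ in $G$. If $G$ is only assumed not to be Hamilton-connected, the same holds with "at most $n/2$".*

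This solves Problem 1 for finite and infinite families alike.

**Theorem 4.** *For every family $\mathcal H$ of graphs, the following are equivalent.*

1. *For some $k$, every $k$-connected $\mathcal H$-free graph is Hamilton-connected.*
2. *For some $k$, every $k$-connected $\mathcal H$-free graph is hamiltonian.*
3. *For some $k$, every $k$-connected $\mathcal H$-free graph of even order has a perfect matching.*
4. *For some $k$, every $k$-connected $\mathcal H$-free graph has a spanning tree of maximum degree at most $k$.*
5. *For some $k$, there is no $k$-barrier $(F,S)$ with $F$ being $\mathcal H$-free.*

For example, Sumner's theorem now implies that highly connected $K_{1,r}$-free graphs are hamiltonian. We also obtain counterparts of Theorem 1 and of the characterization in [6], with no assumption about claws.

**Corollary 1.** *A family of at most two connected graphs, each with an edge, satisfies the statements of Theorem 4 if and only if it contains a star.*

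**Corollary 2.** *Let $H$ be a connected graph with an edge. Consider the graphs $G$ in which every end-vertex of every induced copy of $H$ has degree at least $|V(G)|/2$. All sufficiently highly connected such graphs are hamiltonian if and only if $H$ is a star.*

The Hamilton cycles are supplied by the following criterion.

**Theorem 5.** *Let $x,y$ be distinct vertices of a $2500$-tough graph $G$. Let $\mathcal K$ be a family of disjoint cliques of order $2500$ in $G-\{x,y\}$, and let $U$ be the set of vertices of $G$ outside these cliques. If $|N(X)|\ge9|X|$ for every $X\subseteq U$, then $G$ has a Hamilton $(x,y)$-path.*

Theorem 5 also applies to two conditions that are not hereditary. Lovász [18] asked whether every connected vertex-transitive graph has a Hamilton path. This is known for large dense graphs [8], and Ma and Zhao [19] recently obtained a linear bound on the circumference. The next result needs no density assumption.

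**Theorem 6.** *Every connected vertex-transitive graph with a clique of order $25000$ is Hamilton-connected.*

Saito [24] conjectured that a connected graph on at least three vertices is hamiltonian if, in each closed neighborhood, the connectivity is at least the independence number. This extends a conjecture of Oberly and Sumner [22]. We prove it with a polynomial in place of the independence number, and with no common bound over the vertices. Let $\alpha(v)$ be the independence number of $G[N(v)]$, and put $r(v)=R(2500,\alpha(v)+1)+2$, where $R$ denotes the Ramsey number.

**Theorem 7.** *If $G$ is connected and $G[N[v]]$ is $2500\,r(v)$-connected for every vertex $v$, then $G$ is Hamilton-connected.*

The proof of Theorem 3 gives $f(k)=\exp(O(k^2\log k))$. It does not settle the exact thresholds proposed in [12, 20].

## 2 Some preliminaries

Besides the matching theorems of Hall and Tutte, we use two known results.

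**Theorem 8** (Bondy and Chvátal [3]). *Let $u,v$ be nonadjacent vertices of a graph $G$ on $n$ vertices. If $d(u)+d(v)\ge n$ and $G+uv$ is hamiltonian, then so is $G$. If $d(u)+d(v)\ge n+1$ and $G+uv$ is Hamilton-connected, then so is $G$.*

**Theorem 9** (Kwan, Letzter, Sudakov and Tran [17]). *For every $\ell$ there is $c_\ell>0$ such that, for large $d$, every $K_\ell$-free graph of minimum degree at least $d$ has an induced bipartite subgraph of minimum degree at least $c_\ell\log d/\log\log d$.*

An edge *crosses* a partition of the vertex set if its ends lie in different classes. The next lemma follows from a theorem of Aharoni and Berger [1] and a domination bound in [21]. We give a direct proof by Haxell's method [11].

**Lemma 1.** *Let $R_1,\dots,R_p$ be disjoint multigraphs, and let $\Gamma$ be a graph whose vertices are their edges. Suppose that, for all partitions $\mathcal Q_i$ of $V(R_i)$ with $c=\sum_i(|\mathcal Q_i|-1)\ge1$ and every set $X$ of at most $2c-2$ edges, some edge of some $R_i$ crosses $\mathcal Q_i$ and has no $\Gamma$-neighbor in $X$. Then the $R_i$ have spanning trees whose edges together are independent in $\Gamma$.*

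*Proof.* Suppose not. Let $I$ range over the spanning forests of $\bigcup R_i$ that are independent in $\Gamma$ and, subject to this, have the most edges. Consider sequences of edges $e_1,\dots,e_j$ with $j\ge0$, and let $Y_i$ be the set of $\Gamma$-neighbors of $e_i$ in $I$. We require that

- (a) $e_i$ joins two components of $I-(Y_1\cup\dots\cup Y_{i-1})$;
- (b) $e_i$ has no $\Gamma$-neighbor in $\{e_1,\dots,e_{i-1}\}\cup Y_1\cup\dots\cup Y_{i-1}$;
- (c) $Y_i\neq\emptyset$ for $i<j$.

By (b), the $Y_i$ are disjoint, so $j$ is bounded. Choose $I$ and the sequence so that $(|Y_1|,\dots,|Y_j|,\infty)$ is lexicographically smallest.

Suppose that no $Y_i$ is empty. The components of $I-\bigcup Y_i$ give partitions with $c\ge1+\sum|Y_i|$. The set $X=\{e_1,\dots,e_j\}\cup\bigcup Y_i$ has at most $2c-2$ elements. The hypothesis therefore extends the sequence, contrary to its choice.

Hence $j\ge1$ and $Y_j=\emptyset$. If $e_j\in I$, then (a) puts $e_j$ in an earlier $Y_i$, which contradicts (b). So $I+e_j$ is larger than $I$ and independent in $\Gamma$, and it must contain a cycle. By (a), this cycle contains an edge $e\in Y_i$ for some $i<j$. Take $i$ smallest, and put $I'=I-e+e_j$.

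For $h\le i$, deleting $Y_1\cup\dots\cup Y_{h-1}$ leaves the same partition into components in $I'$ as in $I$. Thus $e_1,\dots,e_i$ is a valid sequence for $I'$. By (b), its neighbor sets are $Y_1,\dots,Y_{i-1},Y_i\setminus\{e\}$. This contradicts our choice. $\square$

Call a multigraph *$k$-rich* if every partition of its vertex set into $q$ classes is crossed by at least $k(q-1)$ edges.

**Lemma 2.** *The conclusion of Lemma 1 holds if every $R_i$ is $k$-rich and $\Gamma$ has maximum degree at most $k/2$, where $k\ge1$.*

*Proof.* There are at least $kc$ crossing edges, and at most $k(c-1)$ edges have a $\Gamma$-neighbor in $X$. $\square$

The remaining two lemmas produce barriers. Fix $k\ge2$. A vertex set $X$ disjoint from $S$ is an *$m$-piece for $S$* if one of the following holds:

- $X$ is a single vertex with at least $m$ neighbors in $S$;
- $G[X]$ is $k$-connected and has odd order, and there is a matching of $m$ edges between $X$ and $S$.

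The cost function in the next proof is adapted from Penev, Thomassé and Trotignon [23].

**Lemma 3.** *Let $m>k$, and let $G$ be $\big(m(m+1)+2(k+1)^2\big)$-connected. If $G-S$ is disconnected, then each component $C$ of $G-S$ contains an $m$-piece for $S$.*

*Proof.* Put $p=k+1$. For $I\subseteq V(C)$, define
$$\operatorname{cost}(I)=\sum_{v\in V(C)\setminus I}\min\{p,\,|N(v)\cap I|\}.$$
Since $V(C)$ has cost $0$, we can choose a minimal nonempty $I$ of cost at most $2p^2$. Let $B$ be the set of vertices in $V(C)\setminus I$ with at least $p$ neighbors in $I$, and put $H=G[I\cup B]$.

Suppose that a set $Z$ with $|Z|<p$ separates $H$ into nonempty sides $A_1,A_2$. Each vertex of $B$ has a neighbor in $I\setminus Z$, so both sets $I_j=I\cap A_j$ are nonempty. A vertex of $Z$ contributes at most $2p$ to $\operatorname{cost}(I_1)+\operatorname{cost}(I_2)$. Any other vertex contributes no more to this sum than to $\operatorname{cost}(I)$. The sum is therefore less than $4p^2$, contrary to the minimality of $I$. So no such $Z$ exists.

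The set $N(I)\setminus I$ is a vertex cut of $G$, and at most $2p^2$ of its vertices lie in $C$. Hence $I$ has at least $m(m+1)$ neighbors in $S$. If one vertex of $I$ has $m$ of them, it is the required piece.

Otherwise take a maximal matching between $I$ and $S$. Every neighbor of $I$ in $S$ is adjacent to a matched vertex of $I$, so the matching has at least $m+1$ edges. In particular, $H$ has more than $p$ vertices and is $(k+1)$-connected. Deleting one vertex if $H$ has even order gives an $m$-piece. $\square$

**Lemma 4.** *Let $t\ge1$ be an integer, and put $m=32k^2t$. Let $X_1,\dots,X_c$ be disjoint $m$-pieces for $S$ with no edges between them, where $c\ge1$ and $|S|\le tc$. Then some set $T\subseteq S$ and some of the pieces together induce a graph $F$ such that $(F,T)$ is a $k$-barrier.*

*Proof.* Let $A_i$ consist of $m$ vertices of $S$ witnessing that $X_i$ is an $m$-piece. Put each vertex of $S$ into a set $S'$ independently with probability $1/(8kt)$. Call $X_i$ *good* if $|A_i\cap S'|\ge2k$.

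The variable $|A_i\cap S'|$ has mean $4k$ and variance at most $4k$. By Chebyshev's inequality, $X_i$ is good with probability at least $1/2$. The expected value of $2k|S'|$ is at most $c/4$. We can therefore fix $S'$ so that more than $2k|S'|$ pieces are good. For each good piece choose $A_i'\subseteq A_i\cap S'$ of size $2k$.

We now use a minimality argument of the kind introduced by Mader. For $T\subseteq S'$, let $e(T)$ count the good pieces with $A_i'\subseteq T$. Choose a minimal $T$ with
$$|T|>k\quad\text{and}\quad e(T)\ge2k(|T|-k)+k.\tag{1}$$
The set $S'$ satisfies (1), so $T$ exists. Since $e(T)>0$, we have $|T|\ge2k$, and hence $e(T)\ge k|T|$.

Let $J$ be the bipartite graph between $T$ and the pieces counted by $e(T)$, in which $X_i$ is joined to $A_i'$. We show that $J$ is $k$-connected. Suppose that a set $Z$ with $|Z|<k$ separates $J$ into two sides. Each side meets $T$, since pieces have degree $2k$. Let $T_j$ consist of the vertices of $T$ in side $j$ or in $Z$. Then $T_1,T_2$ are proper subsets of $T$, and
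$$|T_1|+|T_2|\le|T|+k-1,\qquad e(T)\le e(T_1)+e(T_2)+k-1.$$
If $|T_j|\le k$, then $e(T_j)=0$. Otherwise $e(T_j)<2k(|T_j|-k)+k$ by minimality. In every case it follows that $e(T)<2k(|T|-k)+k$, contrary to (1).

Let $F$ be induced by $T$ and these pieces, and delete a set $Z$ of fewer than $k$ vertices from $F$. As $J$ is $k$-connected, the set $T\setminus Z$ and the pieces missed by $Z$ lie in one component. A piece that meets $Z$ either disappears, or remains connected and keeps one of its $2k$ matching edges to $T$. Thus $F$ is $k$-connected. The components of $F-T$ are the $e(T)\ge k|T|$ pieces, and all have odd order. $\square$

## 3 Proof of Theorem 5

We cover $U$ by disjoint paths that end in the cliques of $\mathcal K$. One spanning tree on $\mathcal K$ makes this path system connected, and a second corrects its parities. This use of two trees goes back to Jaeger [13]. Hypergraph versions of Hall's theorem were applied to tough chordal graphs by Kabela and Kaiser [14].

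Put $W=V(G)\setminus U$.

**Claim 1.** *Each $u\in U$ can be assigned six neighbors, its children, so that every vertex has at most one parent, $x$ and $y$ have none, and the parent relation has no directed cycle.*

*Proof.* For nonempty $X\subseteq U$ we have $|N(X)\setminus\{x,y\}|\ge7|X|$. Hall's theorem gives pairwise disjoint sets of seven neighbors. Each vertex has at most one parent, so the directed cycles are disjoint. Discard one arc from each cycle, and then keep six children of each vertex of $U$. $\square$

Passing repeatedly to a child always ends in $W$. Two vertices with the same parent are *siblings*.

A *labeling* is a map $\lambda:V(G)\to\mathcal K$ that sends each vertex of $W$ to its own clique. For a subgraph $F$ of $G$, let $F^\lambda$ be the multigraph on $\mathcal K$ with an edge $\lambda(u)\lambda(v)$ for each edge $uv$ of $F$. Loops are allowed.

**Claim 2.** *There is a subgraph $F$ of $G-\{x,y\}$ with maximum degree at most $4$ such that each $u\in U$ has at most four children in $F$, and $F^\lambda$ is $26$-rich for every labeling $\lambda$.*

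*Proof.* Name two children of each $u\in U$ its *first* and *second* child. The *descent* of $u$ is the path that moves from $u$ to its first child and then follows second children until it reaches $W$. A vertex of $W$ has a trivial descent. Descents of distinct vertices are edge-disjoint: tracing an edge upward through second children until we reach a first child identifies the initial vertex. Let $\lambda_0(u)$ be the clique in which the descent of $u$ ends.

Take 52 disjoint copies of $(G-\{x,y\})^{\lambda_0}$. Two edges, from the same or different copies, are adjacent in $\Gamma$ if an end of one in $G$ equals or is a sibling of an end of the other.

To check the hypothesis of Lemma 1, take the given partition with the most classes, say $q\ge2$. Then $|X|\le104(q-1)-2$. Let $S$ consist of $x$, $y$, the ends of the edges in $X$, and the siblings of these ends. Then $|S|\le1248(q-1)$.

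Each clique has 2500 vertices, so at least $(q+1)/2$ classes contain a clique that is not contained in $S$. Suppose that no edge of $G-S$ crosses the partition under $\lambda_0$. Then $G-S$ has at least $(q+1)/2>1$ components, and toughness gives $|S|\ge1250(q+1)$, a contradiction. A crossing edge of $G-S$ has no $\Gamma$-neighbor in $X$, as required.

Lemma 1 gives a matching $M$ of $G-\{x,y\}$ such that $M^{\lambda_0}$ is the union of 52 edge-disjoint spanning trees. No two edges of $M$ have sibling ends. Let $F$ be the union of $M$ and the descents of the ends of its edges.

At a vertex of $F$ there is at most one edge of $M$, one edge to the parent, and two edges to the first and second children. So $F$ has maximum degree at most 4. The children of $u$ in $F$ are among its first and second children and the two ends of a single edge of $M$.

Finally, take any labeling $\lambda$ and any partition of $\mathcal K$ into $q$ classes. At least $52(q-1)$ edges of $M$ cross it under $\lambda_0$. Each of them, together with its two descents, forms a walk in $F$ between cliques of different classes. This walk contains an edge that crosses under $\lambda$. Every edge of $F$ lies on at most two such walks, once as an edge of $M$ and once on a descent. Hence $F^\lambda$ is 26-rich. $\square$

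For each $u\in U$, choose two distinct children $a(u)$ and $b(u)$ outside $F$. The *$a$-path* of a vertex $v$ is $v,a(v),a(a(v)),\dots$, continued until it reaches $W$. Let $\lambda_a(v)$ be the clique in which it ends. Define $b$-paths and $\lambda_b$ in the same way.

Apply Lemma 2 to disjoint copies of $F^{\lambda_a}$ and $F^{\lambda_b}$, with two edges adjacent in $\Gamma$ if they share an end in $F$. The maximum degree of $\Gamma$ is at most 13. We obtain disjoint sets $T_a,T_b\subseteq E(F)$ whose union is a matching and which form spanning trees of $F^{\lambda_a}$ and $F^{\lambda_b}$, respectively.

Add the edge $xy$ if it is absent. For $T\subseteq T_b$, put $M_T=T_a\cup T\cup\{xy\}$. Call a vertex $v$ *served* if

- $v$ is an end of an edge of $M_T$, or
- $v=a(u)$ for some $u\in U$, or
- $v=b(u)$ for some $u\in U$ that is not served.

This recursive definition is valid because the parent relation is acyclic. The three cases exclude one another. Let $J_T$ consist of $M_T$, the edges $u\,a(u)$ for all $u\in U$, and the edges $u\,b(u)$ for all $u\in U$ that are not served.

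**Claim 3.** *The graph $J_T$ is a union of disjoint paths that cover $U$ and have their ends in $W$. For some $T$, every clique of $\mathcal K$ contains an even number of these ends.*

*Proof.* Each $u\in U$ has degree two in $J_T$. One edge is $u\,a(u)$, and the other is the edge that serves $u$ or else $u\,b(u)$. A vertex of $W$ has degree one if it is served and degree zero otherwise. A cycle of $J_T$ would lie in $U$ and would contain $a(u)$ whenever it contains $u$, which is impossible. This proves the first assertion.

Let $uv\in T_b$. The $b$-paths of $u$ and $v$ are disjoint, since parents are unique and neither $u$ nor $v$ is of the form $b(z)$. Adding $uv$ to $T$, or removing it, reverses whether each vertex on these two paths is served. It affects no other vertex.

Thus this operation changes the parity of the number of ends in exactly the two cliques $\lambda_b(u)$ and $\lambda_b(v)$. The total number of ends is even, and $T_b$ forms a spanning tree of $F^{\lambda_b}$. Hence a suitable $T$ makes all parities even. $\square$

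Fix such a $T$. Form a multigraph on $\mathcal K$ with one edge for each path of $J_T$, joining the cliques that contain its ends. All its degrees are even, and it has an edge because $xy\in E(J_T)$.

For $uv\in T_a$, the path of $J_T$ through $uv$ consists of this edge and the $a$-paths of $u$ and $v$. It therefore joins $\lambda_a(u)$ to $\lambda_a(v)$. So the multigraph is connected and has an Euler tour.

Follow this tour, joining consecutive paths by edges inside the cliques. At one passage through each clique, insert all its unused vertices. The result is a Hamilton cycle through $xy$. Deleting $xy$ gives the required path. $\square$

## 4 Proofs of the remaining results

### Proof of Theorem 3

By Theorem 9, there is an integer $D$ such that every $K_{2500}$-free graph of minimum degree at least $D$ has an induced bipartite subgraph of minimum degree at least $64k^2$. Put
$$t=\max\{2500,\,9(D+2)\},\qquad m=64k^2t,\qquad f(k)=m(m+1)+2(k+1)^2.$$

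Call a vertex *heavy* if its degree is at least $n/2$, or more than $n/2$ for the second assertion of the theorem. Obtain $G'$ from $G$ by making the heavy vertices a clique. By Theorem 8, $G'$ is not Hamilton-connected in either case. Choose vertices $x,y$ that are not joined by a Hamilton path of $G'$.

A vertex that is not heavy has the same neighbors in $G$ and $G'$. Hence a piece of $G'$ without heavy vertices is also a piece of $G$.

*Case 1: $G'$ has a $K_{2500}$-free induced subgraph of minimum degree at least $D$.* Then $G'$ has an induced bipartite subgraph of minimum degree at least $64k^2$, with parts $A$ and $S$, where $|A|\ge|S|$. At most one vertex of $A$ is heavy. The other $c\ge|S|/2$ vertices of $A$ are pairwise nonadjacent $64k^2$-pieces for $S$. Lemma 4, applied in $G$ with ratio $2$, gives the required barrier.

*Case 2: $G'$ is not $t$-tough.* Choose $S$ such that $G'-S$ is disconnected and has more than $|S|/t$ components. At most one component contains heavy vertices, so $c\ge|S|/(2t)$ of them contain none, and $c\ge1$. By Lemma 3, each of these contains an $m$-piece for $S$. Lemma 4, applied in $G$ with ratio $2t$, gives the required barrier.

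*Case 3: neither of the above holds.* Take a maximal family $\mathcal K$ of disjoint cliques of order 2500 in $G'-\{x,y\}$, and define $U$ as in Theorem 5. The graph $G'[U\setminus\{x,y\}]$ is $K_{2500}$-free. Each of its nonempty induced subgraphs has a vertex of degree less than $D$, so it is $D$-colorable.

Every nonempty $X\subseteq U$ therefore contains an independent set $I$ of $G'$ with $|I|\ge|X|/(D+2)$. In $G'$ we have $|N(I)|\ge t|I|$, by toughness if $|I|\ge2$ and by connectivity if $|I|=1$. Thus $|N(X)|\ge9|X|$. Theorem 5 now gives a Hamilton $(x,y)$-path of $G'$, a contradiction. $\square$

### Proofs of Theorem 4 and the corollaries

Statement 1 implies statement 2, which implies statements 3 and 4. Statement 5 implies statement 1 by Theorem 3.

Suppose that statement 5 fails. For every $k$ there is then a $(k+1)$-barrier $(F,S)$ with $F$ being $\mathcal H$-free. Deleting $S$ from a tree of maximum degree at most $k$ leaves at most $k|S|$ components, so $F$ violates statement 4. Deleting one vertex of $S$ if $F$ has odd order leaves a $k$-connected $\mathcal H$-free graph of even order. By Tutte's condition it has no perfect matching, so statement 3 fails too. This proves Theorem 4.

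In a $k$-barrier $(F,S)$, some vertex of $S$ has neighbors in $k$ components of $F-S$. Thus $F$ contains an induced $K_{1,k}$ with its end-vertices outside $S$. By Theorems 3 and 4, this proves the "if" parts of both corollaries.

For the converses, consider $K_{k,k^2}$ and the graph obtained from it by making the smaller side a clique. Both give $k$-barriers. A connected induced subgraph with an edge that is not a star is bipartite with a 4-cycle in the first graph, and contains a triangle in the second. Hence, if $H$ is not a star, one of the two graphs is $H$-free. This proves Corollary 2.

It also shows that a family in Corollary 1 with no star could only work if each of its members contained a cycle of length at most four. But Lemma 4, applied to the incidence graph of a large projective plane, gives $k$-barriers with no such cycle. This proves Corollary 1. $\square$

### Proof of Theorem 6

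Let $G$ have $n$ vertices and a clique of order $\omega=25000$. We first bound the toughness, using Hamidoune's method of atoms in the form described by Tao [10].

Let $\mathcal O_0$ be the orbit of this clique under $\operatorname{Aut}(G)$. Successively choose edge orbits $\mathcal O_1,\dots,\mathcal O_p$, each reducing the number of components of the hypergraph formed by the preceding orbits, until the hypergraph is connected. At each stage the components have equal order, so those of $\mathcal O_0\cup\dots\cup\mathcal O_j$ have at least $2^j\omega$ vertices.

Every vertex lies in the same number $\rho_j$ of members of $\mathcal O_j$. Give each $Q\in\mathcal O_j$ the weight $w(Q)=2^{-j}/\rho_j$. The total weight at each vertex is less than 2. Define
$$\Phi(X)=\sum_{Q:\,Q\cap X\ne\emptyset}w(Q)\,|Q\setminus X|,\qquad \Psi(X)=\Phi(X)+\frac{\omega|X|}{2n}.$$
The function $\Psi$ is submodular and invariant under automorphisms. Let $A$ be a smallest set minimizing $\Psi$ among the nonempty sets. By submodularity, a nonempty intersection of two images of $A$ is again a minimizer. Hence the images of $A$ partition $V(G)$.

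We show that $\Psi(A)\ge\omega/2$. This is clear if $A=V(G)$. Otherwise let $j$ be smallest such that the members of $\mathcal O_j$ meet $\ell\ge2$ images of $A$. By symmetry, $\ell$ is the same for all these members. Summing their contributions to $\Phi$ over the $n/|A|$ images gives $(\ell-1)2^{-j}n$. Therefore
$$\Phi(A)\ge(\ell-1)2^{-j}|A|.$$
If $j=0$, then $|A|\ge\omega/\ell$. If $j\ge1$, then $|A|\ge2^{j-1}\omega$. In both cases $\Phi(A)\ge\omega/2$.

Consequently $\Phi(X)\ge\frac\omega2(1-|X|/n)$ for every nonempty $X$. Suppose that $G-S$ has $c\ge2$ components. Each $Q$ is a clique, so it meets at most one of them, and its other vertices lie in $S$. Summing over the components gives
$$2|S|\ge\sum_C\Phi(V(C))\ge\frac\omega2(c-1)\ge\frac{\omega c}4.$$
Thus $G$ is $2500$-tough.

Given $x,y$, take a maximal family $\mathcal K$ as in Theorem 5. Each member of $\mathcal O_0$ has at most 2501 vertices in $U$. A set $X\subseteq U$ therefore meets at least $\rho_0|X|/2501$ members, and each of these has at least $\omega-1$ vertices in $N(X)$. Since every vertex lies in $\rho_0$ members, $|N(X)|\ge(\omega-1)|X|/2501\ge9|X|$. Theorem 5 applies. $\square$

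### Proof of Theorem 7

Give each vertex $v$ the weight $1/r(v)$. Suppose that $G-S$ is disconnected, and let $C$ be one of its components. Choose a minimal set $S_0\subseteq N(V(C))\cap S$ separating $C$ from another fixed component, and take $v\in S_0$ with $r(v)$ largest.

By minimality, $S_0\cap N[v]$ is a vertex cut of $G[N[v]]$. Hence $|S_0|\ge2500\,r(v)$, and $S_0$ has weight at least 2500. Each $z\in S$ has neighbors in at most $\alpha(z)\le r(z)$ components. Summing over the components shows that $G$ is $2500$-tough.

Given $x,y$, take a maximal family $\mathcal K$ as in Theorem 5. By the definition of the Ramsey number, each vertex $z$ has fewer than $r(z)$ neighbors in $U$.

For any vertex $u$, choose $v\in N[u]$ with $r(v)$ largest. Then $u$ has at least $2500\,r(v)$ neighbors, so $N(u)$ has weight at least 2500. Summing over $u\in X\subseteq U$ gives $|N(X)|\ge2500|X|$. Theorem 5 completes the proof. $\square$
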